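\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Outer actions of finite groups]{Outer actions of finite groups on the Razak-Jacelon algebra and other stably finite C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all outer actions of finite groups on the Razak-Jacelon algebra $\W$ up to conjugacy and up to cocycle conjugacy. The invariant consists of the induced action on the hyperfinite II$_1$ factor, the equivariant $KK$-class and a pairing between them. We assume no Rohlin property, representability, $\W$-absorption, strong outerness or UCT. The classification up to conjugacy extends to simple separable nuclear $\Z$-stable C$^*$-algebras with bounded traces and a non-empty compact tracial state space. We also show that strongly outer actions on $\W$ correspond bijectively to outer actions on $\mathcal{O}_2\otimes\mathbb{K}$.
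\end{abstract}
\maketitle

\section{Introduction}
An action on a simple C$^*$-algebra with a unique tracial state is called \textit{strongly outer} if it remains outer on the factor generated by the tracial representation. Many outer actions are not strongly outer, and the traces on their crossed products then carry additional information. The subject of this paper is the classification of arbitrary outer actions of finite groups.

Jones \cite{Jo} classified actions of finite groups on the hyperfinite II$_1$ factor. For C$^*$-algebras, Izumi \cite{Iz} treated actions with the Rohlin property and approximately representable actions. In the purely infinite case such hypotheses were removed by Gabe and Szab\'o \cite{GS2}, who showed that outer actions of a countable amenable group $G$ on stable Kirchberg algebras are classified by $KK^G$.

The Razak-Jacelon algebra $\W$ \cite{Ja}, also written $\W_2$, is the stably projectionless counterpart of $\mathcal{O}_2$. Nawata began the study of its finite group actions in \cite{Na1}. He proved the uniqueness of Rohlin actions, and he classified the outer $\mathbb{Z}_2$-actions that are locally representable in Robert's class by the crossed product and a number $\epsilon(\alpha)$ \cite[Theorems 5.2 and 5.5]{Na1}. After the intermediate steps \cite{Na2} and \cite{Na3}, he showed in \cite{Na4} that $\W$-absorbing outer actions of finite groups are classified by Jones' invariants. These actions are $KK^G$-equivalent to zero. Recently Gardella \cite{Ga1} classified strongly outer amenable actions of groups with the Haagerup property on unital stably finite classifiable C$^*$-algebras up to cocycle conjugacy. That theorem covers neither $\W$ nor actions that fail to be strongly outer.

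For finite groups we remove these restrictions. Let $A$ and $B$ be simple separable nuclear non-unital $\Z$-stable C$^*$-algebras with bounded traces and non-empty compact tracial state spaces. Let $\iota_A\colon A\to\M_A$ be the inclusion into the tracial completion. We prove that two outer actions of a finite group $G$ on $A$ and $B$ are conjugate if and only if there exist a conjugacy $\theta\colon\M_A\to\M_B$ and an invertible $\kappa\in KK^G(A,B)$ such that
$$
[\iota_B]\,\kappa=[\theta\circ\iota_A]\quad\text{in } KK^G(A,\M_B).
$$
If the trace is unique, as for $\W$, this equation need only be checked on the subgroup that acts by inner automorphisms of $\M_A$. If in addition a single twisted crossed product satisfies the UCT, it is an equality of two real characters of a $K_0$-group.

We work with the trace-kernel extension, following Schafhauser \cite{Sc1}, \cite{Sc2} and Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. A compatibility condition of the above kind was introduced for strongly outer actions in \cite{Ga1}. There the absorption of extensions is obtained from a Bernoulli shift in the codomain. We obtain it from outerness in the domain by Kishimoto's lemma, in the spirit of the proof of equivariant property (SI) \cite{Sz2}. This is why strong outerness is not needed. We also replace the usual reindexing argument by an invariant of lifts with values in the $KK^G$-theory of a homotopy pullback.

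The sections are arranged as follows. Section \ref{sec:pre} fixes notation and states the results that we quote. In Section \ref{sec:abs} we classify the equivariant splittings of certain extensions. In Section \ref{sec:cla} we prove the classification theorems (Theorems \ref{thm:main} and \ref{thm:mono}) and derive their versions for cocycle conjugacy and for unital algebras. In Section \ref{sec:W} we list the strongly outer actions on $\W$ (Theorem \ref{thm:strong}) and give a $K$-theoretic classification of $\mathbb{Z}_p$-actions in the equivariant bootstrap class (Theorem \ref{thm:Zp}). The case $p=2$ contains \cite[Theorems 5.2 and 5.5]{Na1}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Throughout, $G$ is a finite group and $\lambda$ is its left regular representation. A $G$-algebra is a C$^*$-algebra with an action of $G$, and an unnamed action is written $x\mapsto g(x)$. Homomorphisms, homotopies and extensions of $G$-algebras are understood to be equivariant. Hilbert modules are countably generated Hilbert $G$-modules, and $\mathbb{L}$ and $\mathbb{K}$ denote the adjointable and the compact operators. We write $D^G$, $D^\dagger$ and $M(D)$ for the fixed point algebra, the unitization and the multiplier algebra. For homomorphisms $\varphi,\psi\colon C\to D$, we write $\varphi\approx_G\psi$ if $\Ad(u_n)\circ\varphi\to\psi$ pointwise for some $G$-invariant unitaries $u_n\in D^\dagger$.

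\subsection{Traces and tracial completions}
Let $\mathcal{S}$ be the class of simple separable nuclear non-unital $\Z$-stable C$^*$-algebras $A$ such that every densely defined lower semicontinuous trace is bounded and the tracial state space $T_1(A)$ is non-empty and compact. Such an algebra has strict comparison \cite[Theorem 4.5]{Ro}: if $a,b\in M_k(A)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T_1(A)$, then $a\precsim b$. We call $A$ \textit{monotracial} if $T_1(A)$ is a point. The algebra $\W$ is the only $KK$-contractible monotracial algebra in $\mathcal{S}$, by \cite{EGLN} and \cite{CE}.

Put $\|a\|_2=\sup_{\tau\in T_1(A)}\tau(a^*a)^{1/2}$. The \textit{tracial completion} $\M_A$ is the C$^*$-algebra of bounded $\|\cdot\|_2$-Cauchy sequences in $A$ modulo the $\|\cdot\|_2$-null sequences \cite{Oz}. The traces and $\|\cdot\|_2$ extend to $\M_A$. The inclusion $\iota_A$ maps the unit ball of $A$ onto a $\|\cdot\|_2$-dense subset of the unit ball of $\M_A$. An action $\alpha$ on $A$ extends to an action $\tilde\alpha$ on $\M_A$. A \textit{tracial conjugacy} is an equivariant isomorphism $\theta\colon\M_A\to\M_B$ that preserves $\|\cdot\|_2$.

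If $A$ is monotracial, then $\M_A=\pi_\tau(A)''$ is the hyperfinite II$_1$ factor. We then put $N(\tilde\alpha)=\{g\in G\mid\tilde\alpha_g\text{ is inner}\}$. By Jones' theorem \cite{Jo}, $\tilde\alpha$ is determined up to conjugacy by $N(\tilde\alpha)$, the characteristic invariant and the inner invariant. The last two are computed from the products, the $G$-translates and the traces of unitaries implementing $\tilde\alpha$ on $N(\tilde\alpha)$.

\subsection{Equivariant $KK$-theory}
Kasparov products are written in the order of composition of maps. For separable $C$ and arbitrary $D$, we define $KK^G(C,D)$ as the inductive limit over the separable $G$-subalgebras of $D$.

Two homomorphisms $\sigma_0,\sigma_1\colon C\to\mathbb{L}(E)$ that agree modulo $\mathbb{K}(E)$, where $E$ is a Hilbert $I$-module, define a class $[\sigma_0,\sigma_1]\in KK^G(C,I)$. It is additive for direct sums, and $[\sigma_0,\sigma_1]+[\sigma_1,\sigma_2]=[\sigma_0,\sigma_2]$. In particular, homomorphisms $\varphi,\psi\colon C\to D$ that agree modulo an ideal $J$ define $[\varphi,\psi]\in KK^G(C,J)$, whose image in $KK^G(C,D)$ is $[\varphi]-[\psi]$.

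\begin{thm}\label{thm:KK}
Let $C$ and $I$ be separable $G$-algebras with $C$ nuclear. \\
(i) The functor $KK^G(C,\cdot)$ is half exact, so every extension gives a natural six-term exact sequence. \\
(ii) Every element of $KK^G(C,I)$ is of the form $[\sigma_0,\sigma_1]$. \\
(iii) Let $0\to I\to Q\xrightarrow{q}C\to0$ be an extension whose boundary map annihilates $1\in KK^G(C,C)$. Then there exist a Hilbert $I$-module $E$ and homomorphisms $\sigma\colon C\to\mathbb{L}(E)$ and $\sigma'\colon C\to\mathbb{L}(I\oplus E)$ such that $\sigma'(q(c))-(c\oplus\sigma(q(c)))$ is compact for all $c\in Q$. \\
(iv) Let $\varphi,\psi\colon C\to M(I)$ agree modulo $I$, and assume that $[\varphi,\psi]=0$. Then there exist $E$, a homomorphism $\sigma\colon C\to\mathbb{L}(E)$ and invariant unitaries $u_n\in1+\mathbb{K}(I\oplus E)$ such that $\Ad(u_n)\circ(\varphi\oplus\sigma)\to\psi\oplus\sigma$ pointwise.
\end{thm}

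For (i) see \cite[\S7]{Ka} and \cite[Proposition 5.7]{KS}. Part (ii) is the Cuntz picture; no cocycles are needed because the operator in a Kasparov module can be averaged over $G$. Part (iii) is the injectivity of the map from $\mathrm{Ext}^G$ to $KK^G_1$ (\cite[\S7]{Ka}, \cite{Th}). It applies because the Choi-Effros theorem and averaging give an equivariant completely positive section. Part (iv) is the stable uniqueness theorem of Gabe and Szab\'o \cite{GS1} for a pair with trivial cocycles. The cocycle in their conclusion defines the action on $E$, and their asymptotically invariant unitaries become invariant after averaging and polar decomposition.

\subsection{Outer actions and pure states}
Outerness enters the absorption argument through the following well-known lemma.

\begin{lem}\label{lem:Kis}
Let $C$ be a simple C$^*$-algebra with an outer action of $G$, and let $\mu$ be a pure state on $C$. For any finite set $F\subset C$ and $\delta>0$, there exists a positive element $e\in C$ of norm one such that
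$$
\|ede-\mu(d)e^2\|<\delta\quad\text{and}\quad\|ed\,g(e)\|<\delta\qquad(d\in F,\ g\neq1).
$$
\end{lem}
\begin{proof}
Suppose that $e$ satisfies some of these finitely many inequalities. If $\eta>0$ is small, then every positive contraction $x$ in the hereditary subalgebra generated by $(e-1+\eta)_+$ satisfies the same ones, because $\|xe-x\|\le\eta$. By excision \cite[Proposition 2.2]{AAP}, some $e$ satisfies all inequalities of the first kind. By \cite[Lemma 1.1]{Ki}, every non-zero hereditary subalgebra contains a positive element of norm one that satisfies a given inequality of the second kind. Hence we can impose these one at a time.
\end{proof}

\section{Equivariant splittings}\label{sec:abs}
In this section $C$ is an algebra in $\mathcal{S}$ with an outer action of $G$. We use a form of the pure largeness condition of Elliott and Kucerovsky \cite{EK}. It does not involve the action.

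\begin{Def}
An extension $0\to I\to Q\xrightarrow{q}C\to0$ is \textit{large} if the following holds. For any positive contraction $e\in Q$ with $\|q(e)\|=1$, any positive contraction $b\in M_k(I)$ and $\varepsilon>0$, there exists a contraction $z\in M_{1,k}(I)$ with $\|z^*ez-b\|<\varepsilon$.
\end{Def}

Given $\sigma\colon C\to\mathbb{L}(E)$, we also write $\sigma$ for the unital extension of $\sigma\circ q$ to $Q^\dagger$. Elements of $Q^\dagger$ act on the Hilbert module $I$ by left multiplication.

\begin{lem}\label{lem:approx}
Let $0\to I\to Q\to C\to0$ be a separable large extension and $E$ a Hilbert $I$-module. Let $\sigma\colon C\to\mathbb{L}(E)$ be a homomorphism and $f\in\mathbb{K}(E)^G$ a positive element. For any finite set $F\subset Q^\dagger$ and $\varepsilon>0$, there exists an invariant $x\in\mathbb{K}(E,I)$ such that $\|x^*cx-f\sigma(c)f\|<\varepsilon$ for all $c\in F$.
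\end{lem}
\begin{proof}
We may assume that $F$ is $G$-invariant. The sign $\approx$ will indicate an error that can be made arbitrarily small for all $c\in F$, the choices being made in the order given.

Let $\rho=|G|^{-1}f\sigma(\cdot)f$, a completely positive map on $C^\dagger$. Fix a pure state $\mu$ on $C$. Since $C$ is simple, non-unital and non-elementary, the GNS representation of $\mu$ is faithful on $C^\dagger$ and its image contains no non-zero compact operator.

By nuclearity, $\rho$ is approximated by maps $\rho_2\circ\rho_1$, where $\rho_1\colon C^\dagger\to M_m$ is unital completely positive and $\rho_2\colon M_m\to\mathbb{K}(E)$ is completely positive. Taking the square root of the matrix $[\rho_2(e_{ij})]$ and replacing $\rho_1$ by its $m$-fold direct sum, we may assume that $\rho_2(e_{ij})=b_i^*b_j$ with $b_i\in\mathbb{K}(E)$. By the matrix form of Glimm's lemma \cite[Section 1.7]{BO}, the map $\rho_1$ is approximated by compressions of the GNS representation. Hence there exist $a_i\in Q$ with
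$$
\rho(q(c))\approx\sum_{i,j}\mu(q(a_i^*ca_j))\,b_i^*b_j .
$$

Apply Lemma \ref{lem:Kis} to the elements $q(a_i^*c\,g(a_j))$ with $c\in F$ and $g\in G$, and lift the resulting element to a positive contraction $e'\in Q$. Put $e=(1-h)^{1/2}e'(1-h)^{1/2}$, where $h$ is far out in an invariant quasicentral approximate unit of $I$. Then $\|q(e)\|=1$, and in $Q$ we have
$$
ea_i^*ca_je\approx\mu(q(a_i^*ca_j))e^2,\qquad ea_i^*c\,g(a_j)g(e)\approx0\quad(g\neq1).
$$

Choose a contraction $t\in\mathbb{K}(E,I^k)$ with $t^*tb_j\approx b_j$ for all $j$, and a positive contraction $b\in M_k(I)$ with $bt\approx t$. Largeness gives a contraction $z\in M_{1,k}(I)$ with $z^*e^2z\approx b$. Put $y=\sum_ia_ieztb_i\in\mathbb{K}(E,I)$. Then $y^*cy\approx\rho(q(c))$, and $y^*c\,g(y)\approx0$ for $g\neq1$. The operator $x=\sum_gg(y)$ is invariant, and
$$
x^*cx=\sum_{g,g'}g\bigl(y^*\,g^{-1}(c)\,(g^{-1}g')(y)\bigr)\approx\sum_gg\bigl(\rho(q(g^{-1}(c)))\bigr)=f\sigma(c)f. \qedhere
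$$
\end{proof}

The next proof is Arveson's proof of Voiculescu's theorem \cite{Ar}, carried out with invariant operators.

\begin{pro}\label{pro:abs}
Let $Q$, $E$ and $\sigma$ be as in Lemma \ref{lem:approx}. There exist invariant unitaries $W_n\colon I\oplus E\to I$ such that, for every $c\in Q$,
$$
W_n(c\oplus\sigma(c))W_n^*-c\in I\quad\text{and}\quad\|W_n(c\oplus\sigma(c))W_n^*-c\|\to0 .
$$
\end{pro}
\begin{proof}
We first construct an invariant isometry $V\in\mathbb{L}(E,I)$ such that $cV-V\sigma(c)$ is compact for all $c$. Let $F_n$ be increasing finite self-adjoint subsets of $Q^\dagger$ that contain $1$ and have dense union. Let $s\in I$ be strictly positive. An invariant quasicentral approximate unit of $\mathbb{K}(E)$ yields positive elements $f_n\in\mathbb{K}(E)^G$ such that $\sum f_n^2=1$ strictly and $\|[f_n,\sigma(c)]\|<2^{-n}$ for $c\in F_n$. Then $\sigma(c)-\sum f_n\sigma(c)f_n$ is compact for all $c$.

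By Lemma \ref{lem:approx}, we can choose inductively invariant $x_n\in\mathbb{K}(E,I)$ such that
$$
\|x_n^*cx_n-f_n\sigma(c)f_n\|<4^{-n},\qquad\|x_m^*cx_n\|<4^{-n},\qquad\|sx_n\|<4^{-n}
$$
for $c\in F_n$ and $m<n$. For the last two conditions, add $c^*x_mx_m^*c$ and $s^2$ to the finite set; these elements lie in $I\subset\ker\sigma$.

The first two conditions with $c=1$ show that the partial sums of $\sum x_n$ are bounded and converge pointwise on $E$. The third shows that $\sum x_n^*$ converges pointwise on $I$. Thus $X=\sum x_n$ is adjointable and invariant. For $c\in\bigcup F_n$, the difference $X^*cX-\sum f_n\sigma(c)f_n$ is a norm convergent sum of compact operators. Moreover $\|X^*X-1\|\le\sum(2n-1)4^{-n}<1$. Hence $V=X(X^*X)^{-1/2}$ is an invariant isometry, and $V^*cV-\sigma(c)$ is compact for all $c$. Expanding $(cV-V\sigma(c))^*(cV-V\sigma(c))$, we see that $cV-V\sigma(c)$ is compact.

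Now apply this construction to the infinite repeat $\sigma^\infty$ on $E^\infty$. Let $V_n$ be the resulting isometry, preceded by the shift of $E^\infty$ by $n$ places. Then $cV_n-V_n\sigma^\infty(c)$ is compact and tends to zero in norm. Identify $E\oplus E^\infty$ with $E^\infty$. The unitaries $W_n(\xi,\eta)=(1-V_nV_n^*)\xi+V_n(\eta,V_n^*\xi)$ have the required properties.
\end{proof}

\begin{thm}\label{thm:split}
Let $0\to J\to Q\to C\to0$ be a large extension, not necessarily separable. \\
(i) If the boundary map annihilates $1\in KK^G(C,C)$, then there exists a splitting homomorphism $C\to Q$. \\
(ii) For any splitting $\varphi$ and $z\in KK^G(C,J)$, there exists a splitting $\psi$ with $[\psi,\varphi]=z$. \\
(iii) If $\varphi$ and $\psi$ are splittings with $[\varphi,\psi]=0$, then $\varphi\approx_G\psi$.
\end{thm}
\begin{proof}
Let $Q_1\subset Q$ be a separable $G$-subalgebra that maps onto $C$. Given $Q_n$, choose a countable dense set of pairs $(e,b)$ over $Q_n$ as in the definition of largeness. Let $Q_{n+1}$ be the $G$-subalgebra generated by $Q_n$ and the entries of corresponding elements $z$, for all rational $\varepsilon>0$. The closure of $\bigcup Q_n$ is a separable large extension of $C$. Since $Q_1$ is arbitrary, we may assume that $Q$ is separable. We write $I$ for $J$ and regard $Q$ as a subalgebra of $M(I)\oplus C$. A splitting is then the same as a homomorphism $\varphi\colon C\to M(I)$ with $\varphi(q(c))-c\in I$ for all $c\in Q$.

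(i) Take $\sigma$ and $\sigma'$ from Theorem \ref{thm:KK} (iii) and $W_1$ from Proposition \ref{pro:abs}. Then $\Ad(W_1)\circ\sigma'$ is a splitting.

(ii) Write $z=[\sigma_0,\sigma_1]$ on a module $E$. Proposition \ref{pro:abs} gives an invariant unitary $W\colon I\oplus E^\infty\to I$ such that $\varphi_0=\varphi\oplus\sigma_1^\infty$ and $\varphi_1=\Ad(W^*)\circ\varphi$ agree modulo compact operators. Let $S\colon(I\oplus E^\infty)\oplus E\to I\oplus E^\infty$ be a unitary that relabels the copies of $E$, so that $\Ad(S)\circ(\varphi_0\oplus\sigma_1)=\varphi_0$. Put $\varphi_2=\Ad(S)\circ(\varphi_1\oplus\sigma_0)$. Then $[\varphi_2,\varphi_0]=[\varphi_1,\varphi_0]+z$, that is, $[\varphi_2,\varphi_1]=z$. Hence $\psi=\Ad(W)\circ\varphi_2$ is as required.

(iii) Take $\sigma$ and $u_k$ from Theorem \ref{thm:KK} (iv), and then $W_n$ from Proposition \ref{pro:abs}. Since $Q$ contains both $\varphi(C)$ and $\psi(C)$, the same unitaries satisfy
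$$
\Ad(W_n)\circ(\varphi\oplus\sigma)\to\varphi\quad\text{and}\quad\Ad(W_n)\circ(\psi\oplus\sigma)\to\psi .
$$
Therefore the invariant unitaries $v_n=W_nu_nW_n^*\in1+I$ satisfy $\Ad(v_n)\circ\varphi\to\psi$.
\end{proof}

\begin{rem}
Part (iii) is an approximate form of Szab\'o's $KK$-uniqueness theorem \cite{Sz3} in our setting. The proof above does not use $K_1$-injectivity.
\end{rem}

\section{Classification of outer actions}\label{sec:cla}
Let $\alpha$ and $\beta$ be outer actions of $G$ on $A,B\in\mathcal{S}$. Until Theorem \ref{thm:main}, we assume that a tracial conjugacy is given. We use it to regard $A$ and $B$ as $G$-subalgebras of one algebra $\M=\M_A=\M_B$.

Fix a free ultrafilter $\omega$ on $\mathbb{N}$. Let $\omega^2$ be the ultrafilter on $\mathbb{N}^2$ that computes $\lim_{n\to\omega}\lim_{m\to\omega}$. Let $C,D\in\{A,B\}$ and $\U\in\{\omega,\omega^2\}$. We write $D_\U$ for the norm ultrapower, so that $D_{\omega^2}=(D_\omega)_\omega$, and $c_D\colon D\to D_\U$ for the constant embedding. Let $\M^\U\supset\M$ be the algebra of bounded families in $\M$ modulo those that are $\|\cdot\|_2$-null along $\U$. By density of the unit balls, we have an extension
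$$
0\to J\to D_\U\xrightarrow{q}\M^\U\to0 .
$$
A \textit{lift} is a homomorphism $\chi\colon C\to D_\U$ with $q(\chi(c))=c$ for all $c\in C$. In other words, it is a splitting of $0\to J\to q^{-1}(C)\to C\to0$.

\begin{lem}\label{lem:large}
The extension $0\to J\to q^{-1}(C)\to C\to0$ is large.
\end{lem}
\begin{proof}
Represent $e$ and $b$ by positive contractions $e_i\in D$ and $b_i\in M_k(D)$. Let $0<\varepsilon<1$, and put $a=q(e)$ and $f(t)=(t-1+\varepsilon)_+$. Each $\tau\in T_1(D)$ is non-zero on $C$ by density, and hence faithful on $C$. Since $f(a)\neq0$ and $T_1(D)$ is compact, there exists $\gamma>0$ such that $\tau(f(a))\ge2\gamma$ for all $\tau$. For $\U$-most $i$ and all $\tau$, we therefore have
$$
d_\tau((b_i-\varepsilon)_+)\le\varepsilon^{-1}(\tau\otimes\mathrm{Tr})(b_i)<\gamma\le\tau(f(e_i))\le d_\tau(f(e_i)).
$$
By strict comparison, there exist $z_i\in M_{1,k}(D)$ with $z_i^*z_i=(b_i-2\varepsilon)_+$ and $z_iz_i^*\in\overline{f(e_i)Df(e_i)}$. Then $z=(z_i)$ has entries in $J$ and $\|ez-z\|\le\varepsilon$. Hence $\|z^*ez-b\|\le3\varepsilon$.
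\end{proof}

A homomorphism $\psi\colon B\to A_\omega$ induces $\psi_\omega\colon B_\omega\to A_{\omega^2}$. The following lemma is a form of Elliott's intertwining argument.

\begin{lem}\label{lem:int}
Let $\varphi\colon A\to B_\omega$ and $\psi\colon B\to A_\omega$ be homomorphisms such that $\psi_\omega\circ\varphi\approx_Gc_A$ and $\varphi_\omega\circ\psi\approx_Gc_B$. Represent them by equivariant completely positive contractions $\varphi_n$ and $\psi_m$. Then for any $S\in\omega$ there exists a conjugacy $\Phi\colon A\to B$ of the form $\Phi=\lim_k\Ad(v_k)\circ\varphi_{n_k}$, where $n_k\in S$ and the $v_k\in B^\dagger$ are invariant unitaries.
\end{lem}
\begin{proof}
The maps $\varphi_n$ and $\psi_m$ exist by the Choi-Effros theorem and averaging. Invariant unitaries in an ultrapower are represented by sequences of invariant unitaries.

For a finite set $F\subset A$, call $n$ \textit{$(F,\varepsilon)$-good} if some invariant unitary $u\in(A_\omega)^\dagger$ satisfies $\|u\psi(\varphi_n(a))u^*-a\|<\varepsilon$ for all $a\in F$. By assumption, $\omega$-most $n$ are $(F,\varepsilon)$-good. Let $n$ be such an index and let $v\in B^\dagger$ be any invariant unitary. Representing $u\psi^\dagger(v)^*$ by invariant unitaries $u_m$, we obtain
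$$
\|\Ad(u_m)\circ\psi_m\circ\Ad(v)\circ\varphi_n(a)-a\|<\varepsilon\qquad(a\in F)
$$
for $\omega$-most $m$. The same holds with $A$ and $B$ exchanged.

We now choose $F_k,n_k,v_k,F_k',m_k,w_k$ in this order for $k=1,2,\dots$. Here $F_k\subset A$ and $F_k'\subset B$ are increasing finite sets with dense unions, $n_k\in S$ is $(F_k,2^{-k})$-good, and $m_k$ is $(F_k',2^{-k})$-good. By the previous paragraph, we can arrange that $\Phi_k=\Ad(v_k)\circ\varphi_{n_k}$ and $\Psi_k=\Ad(w_k)\circ\psi_{m_k}$ satisfy $\Phi_k(F_k)\subset F_k'$, $\Psi_k(F_k')\subset F_{k+1}$ and
$$
\|\Psi_k\Phi_k(a)-a\|<2^{-k}\quad(a\in F_k),\qquad\|\Phi_{k+1}\Psi_k(b)-b\|<2^{-k}\quad(b\in F_k').
$$
We also require $\Phi_k$ to be multiplicative on $F_k$ up to $2^{-k}$. This is possible because each index has only to lie in finitely many sets belonging to $\omega$.

Then $\|\Phi_{k+1}(a)-\Phi_k(a)\|<2^{1-k}$ for $a\in F_k$, and similarly for $\Psi_k$. So both sequences converge pointwise. The limits are equivariant and mutually inverse, and the first is a $*$-homomorphism.
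\end{proof}

Let $i_1,i_2\colon\M^\omega\to\M^{\omega^2}$ send $(x_n)_n$ to $(x_n)_{n,m}$ and to $(x_m)_{n,m}$, respectively.

\begin{pro}\label{pro:key}
Let $\M'$ be a $G$-algebra containing $\M$, and let $p\colon\M'\to\M^\omega$ be a homomorphism that is the identity on $\M$. Assume that $i_1\circ p$ and $i_2\circ p$ are homotopic through homomorphisms that are the identity on $\M$. If an invertible $\kappa\in KK^G(A,B)$ satisfies
$$
[\iota_B]\,\kappa=[\iota_A]\quad\text{in }KK^G(A,\M'),
$$
then there exists a conjugacy $\Phi\colon A\to B$. Given projections $r\in A^G$ and $r'\in B^G$ with $\kappa[r]=[r']$ in $K_0^G(B)$, we can arrange that $[\Phi(r)]=[r']$.
\end{pro}
\begin{proof}
For a $G$-algebra $X\supset A$ and a homomorphism $\pi\colon Y\to X$, put
$$
P(Y,X)=\{(a,f,y)\in A\oplus C([0,1],X)\oplus Y\mid f(0)=a,\ f(1)=\pi(y)\}.
$$
Let $\pr_1$ and $\pr_2$ be the projections onto $A$ and $Y$. Put $\kappa_A=1$ and $\kappa_B=\kappa$. For $C\in\{A,B\}$, consider the extension
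$$
0\to C_0((0,1),\M')\to P(C,\M')\to A\oplus C\to0 .
$$
Up to sign, its boundary map sends $(s,t)\in KK^G(A,A\oplus C)$ to $[\iota_A]s-[\iota_C]t\in KK^G(A,\M')$. By assumption, we can therefore fix $x_C\in KK^G(A,P(C,\M'))$ with $[\pr_1]x_C=1$ and $[\pr_2]x_C=\kappa_C$.

First, we attach an invariant to each lift $\chi\colon C\to D_\U$. Put $p_\omega=p$ and $p_{\omega^2}=i_1\circ p$. Define $\chi^P\colon P(C,\M')\to P(D_\U,\M^\U)$ by $\chi^P(a,f,c)=(a,p_\U\circ f,\chi(c))$, and put
$$
\langle\chi\rangle=\chi^P_*(x_C)\in KK^G(A,P(D_\U,\M^\U)).
$$
This group does not depend on $C$, and $[\pr_1]\langle\chi\rangle=1$. If $\U=\omega^2$, then using $i_2\circ p$ in place of $i_1\circ p$ changes $\chi^P$ by a homotopy and so leaves $\langle\chi\rangle$ unchanged.

The ideal $J$ of $D_\U$ is also an ideal of $P(D_\U,\M^\U)$. The quotient is $\{(a,f)\mid f(0)=a\}$, which is homotopy equivalent to $A$. Since $[\pr_1]\langle c_D\rangle=1$, the six-term sequence reduces to an exact sequence
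\begin{equation}\label{eq:exact}
0\to KK^G(A,J)\to KK^G(A,P(D_\U,\M^\U))\to KK^G(A,A)\to0 .
\end{equation}
For two lifts $\chi,\chi'\colon C\to D_\U$, the maps $\chi'^P$ and $\chi^P$ agree modulo $J$. On every separable $G$-subalgebra, the class of this pair is $[\chi',\chi][\pr_2]$. Hence
\begin{equation}\label{eq:diff}
\langle\chi'\rangle-\langle\chi\rangle=[\chi',\chi]\,\kappa_C\in KK^G(A,J).
\end{equation}
As $\kappa_C$ is invertible, Lemma \ref{lem:large} and Theorem \ref{thm:split} (iii) show that
\begin{equation}\label{eq:unique}
\langle\chi\rangle=\langle\chi'\rangle\ \Longrightarrow\ \chi\approx_G\chi' .
\end{equation}

Next, we show that for any $C$ and $D$ there exists a lift $\chi\colon C\to D_\omega$ with $\langle\chi\rangle=\langle c_D\rangle$. We have $[\iota_C]\kappa_C=[\iota_D]\kappa_D$ in $KK^G(A,\M')$. Applying $p$, we see that the class of the inclusion $C\to\M^\omega$ is $q_*([c_D]\kappa_D\kappa_C^{-1})$. Hence the boundary map annihilates it. By naturality and Theorem \ref{thm:split} (i), there exists a lift $\chi_0$. By \eqref{eq:exact}, the element $z=\langle c_D\rangle-\langle\chi_0\rangle$ lies in $KK^G(A,J)$. Theorem \ref{thm:split} (ii) gives a lift $\chi$ with $[\chi,\chi_0]=z\kappa_C^{-1}$. Then $\langle\chi\rangle=\langle c_D\rangle$ by \eqref{eq:diff}.

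Choose lifts $\varphi\colon A\to B_\omega$ and $\psi\colon B\to A_\omega$ with $\langle\varphi\rangle=\langle c_B\rangle$ and $\langle\psi\rangle=\langle c_A\rangle$. Let $j\colon A_\omega\to(A_\omega)_\omega$ be the constant embedding. We have
$$
q\circ\psi_\omega=i_1\circ q,\qquad q\circ j=i_2\circ q,\qquad\psi_\omega\circ c_B=j\circ\psi .
$$
By the first two equations, the pairs $(\psi_\omega,i_1)$ and $(j,i_2)$ induce homomorphisms from $P(B_\omega,\M^\omega)$ and $P(A_\omega,\M^\omega)$ to $P(A_{\omega^2},\M^{\omega^2})$. For lifts $\chi$ with either domain, these send $\langle\chi\rangle$ to $\langle\psi_\omega\circ\chi\rangle$ and to $\langle j\circ\chi\rangle$, respectively. Therefore
$$
\langle\psi_\omega\circ\varphi\rangle=\langle\psi_\omega\circ c_B\rangle=\langle j\circ\psi\rangle=\langle j\circ c_A\rangle .
$$
By \eqref{eq:unique}, we have $\psi_\omega\circ\varphi\approx_Gc_A$ in $A_{\omega^2}$. In the same way $\varphi_\omega\circ\psi\approx_Gc_B$. Lemma \ref{lem:int} now gives a conjugacy $\Phi$.

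Finally, applying $\pr_2$ to $\langle\varphi\rangle=\langle c_B\rangle$ gives $[\varphi]=[c_B]\kappa$. Thus $[\varphi(r)]=[r']$ in $K_0^G(B_\omega)$. Lift an invariant partial isometry that witnesses this equality. We see that for $\omega$-most $n$, the element $\varphi_n(r)$ is within $1/4$ of an invariant projection of class $[r']$. Taking the set of these $n$ as $S$ in Lemma \ref{lem:int}, we obtain $[\Phi(r)]=[r']$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\alpha$ and $\beta$ be outer actions of a finite group $G$ on $A,B\in\mathcal{S}$. Then $\alpha$ and $\beta$ are conjugate if and only if there exist a tracial conjugacy $\theta\colon\M_A\to\M_B$ and an invertible $\kappa\in KK^G(A,B)$ such that $[\iota_B]\kappa=[\theta\circ\iota_A]$ in $KK^G(A,\M_B)$.
\end{thm}
\begin{proof}
A conjugacy $\Phi$ extends to a tracial conjugacy $\theta$, and we can take $\kappa=[\Phi]$. The converse is Proposition \ref{pro:key} with $\M'=\M$.
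\end{proof}

Now let $A$ and $B$ be monotracial, and put $N=N(\tilde\alpha)$. Choose unitaries $u_h\in\M_A$ with $\tilde\alpha_h=\Ad(u_h)$ for $h\in N$. They form a projective representation of $N$. Let $v\colon N\to M_d$ be a projective unitary representation with the opposite $2$-cocycle, so that $u\otimes v$ is a representation. If $u$ is itself a representation, which we can arrange when $N$ is cyclic, we take $d=1$ and $v=1$. Put
$$
A_v=(A\otimes M_d)\rtimes_{\alpha\otimes\Ad(v)}N ,
$$
and let $\pi_A\colon A_v\to\M_A\otimes M_d$ be the integrated form of $(\iota_A\otimes\id,u\otimes v)$. Given a tracial conjugacy $\theta$, define $B_v$ and $\pi_B$ in the same way, using the unitaries $\theta(u_h)$. Composing with the tracial states gives homomorphisms $t_A\colon K_0(A_v)\to\mathbb{R}$ and $t_B\colon K_0(B_v)\to\mathbb{R}$. A class $\kappa\in KK^G(A,B)$ descends to $\kappa_v\in KK(A_v,B_v)$.

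\begin{thm}\label{thm:mono}
Let $\alpha$ and $\beta$ be outer actions of a finite group $G$ on monotracial algebras $A,B\in\mathcal{S}$, for example $A=B=\W$. The following are equivalent. \\
(i) The actions $\alpha$ and $\beta$ are conjugate. \\
(ii) There exist a tracial conjugacy $\theta$ and an invertible $\kappa\in KK^G(A,B)$ such that $[\iota_B]\kappa=[\theta\circ\iota_A]$ in $KK^N(A,\M_B)$. \\
If $A_v$ satisfies the UCT, they are also equivalent to the following. \\
(iii) There exist a tracial conjugacy $\theta$ and an invertible $\kappa\in KK^G(A,B)$ such that $t_B\circ K_0(\kappa_v)=t_A$.
\end{thm}
\begin{proof}
Clearly (i) implies (ii) and (iii). For the converses, identify $\M_A$ and $\M_B$ with $\M$ by means of $\theta$.

Assume (ii), and put $\M'=\M\otimes C(G/N)$. By Frobenius reciprocity, $KK^G(A,\M')\cong KK^N(A,\M)$, and the inclusion $\M\subset\M'$ induces the restriction map. Hence $[\iota_B]\kappa=[\iota_A]$ in $KK^G(A,\M')$.

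Let $\delta$ be the action of $G$ on the II$_1$ factor $\bigotimes_{n\ge1}B(\ell^2(G/N))$ given in each tensor factor by the regular representation of $G/N$. It is trivial on $N$ and outer on $G/N$. Thus $\tilde\alpha$ and $\tilde\alpha\otimes\delta$ have the same Jones invariants, and we may identify them. For $f\in C(G/N)$, let $f^{(n)}\in\M$ be the corresponding diagonal matrix in the $n$-th tensor factor. Then $p(x\otimes f)=(xf^{(n)})_n$ defines a homomorphism $p\colon\M'\to\M^\omega$.

For $n\neq m$, let $s_{n,m}\in\M$ be the symmetry that flips the $n$-th and $m$-th tensor factors. Then $s=(s_{n,m})\in\M^{\omega^2}$ is an invariant symmetry that commutes with $\M$, and $\Ad(s)\circ i_1\circ p=i_2\circ p$. Conjugation by $\exp(\pi it(1-s)/2)$ for $t\in[0,1]$ gives the homotopy required in Proposition \ref{pro:key}. This proves (i).

Assume (iii). The $N$-algebra $(M_d,\Ad(v))$ is invertible for the tensor product up to Morita equivalence. The action of $N$ on $\M\otimes M_d$ is implemented by the representation $u\otimes v$. Hence the dual Green-Julg theorem \cite[20.2.7]{Bl} gives
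$$
KK^N(A,\M)\cong KK^N(A\otimes M_d,\M\otimes M_d)\cong KK(A_v,\M\otimes M_d).
$$
This isomorphism sends $[\iota_A]$ to $[\pi_A]$ and $[\iota_B]\kappa$ to $[\pi_B]\kappa_v$. A II$_1$ factor has $K_0=\mathbb{R}$ and $K_1=0$. So it is the directed union of separable subalgebras whose $K_1$-group vanishes and whose $K_0$-group is a divisible subgroup of $\mathbb{R}$. By the UCT, the last group above is therefore $\mathrm{Hom}(K_0(A_v),\mathbb{R})$. Thus (ii) holds.
\end{proof}

The argument of \cite[Proposition 5.4]{Na1} reduces cocycle conjugacy to conjugacy.

\begin{cor}\label{cor:cocycle}
Let $\alpha$ and $\beta$ be outer actions of $G$ on stably projectionless algebras $A,B\in\mathcal{S}$. They are cocycle conjugate if and only if $\alpha\otimes\Ad(\lambda)$ and $\beta\otimes\Ad(\lambda)$ are conjugate, that is, satisfy the condition of Theorem \ref{thm:main}.
\end{cor}
\begin{proof}
Let $w$ be a $\beta$-cocycle and put $U=\sum_hw_h\otimes e_{hh}$. Then $w_g\otimes1=Ug(U^*)$ for the action $\beta\otimes\Ad(\lambda)$. This proves necessity.

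Conversely, let $\Phi$ conjugate $\alpha\otimes\Ad(\lambda)$ to $\beta\otimes\Ad(\lambda)$, and let $e$ be the projection onto the constants in $\ell^2(G)$. Every tracial state takes the value $1/|G|$ on both multiplier projections $\Phi(1\otimes e)$ and $1\otimes e$. In this situation \cite[Corollary 2.10]{Na1} gives a multiplier $y$ with $y^*y=\Phi(1\otimes e)$ and $yy^*=1\otimes e$. Then $\Ad(y)\circ\Phi$ maps $A\otimes e$ onto $B\otimes e$. It carries $\alpha$ to the perturbation of $\beta$ by the cocycle $yg(y^*)$.
\end{proof}

\begin{cor}\label{cor:unital}
Let $\alpha$ and $\beta$ be outer actions of $G$ on unital simple separable nuclear stably finite C$^*$-algebras $A$ and $B$. Assume that $\alpha$ and $\beta$ are conjugate to $\alpha\otimes\id_\Z$ and $\beta\otimes\id_\Z$, respectively. Then $\alpha$ and $\beta$ are conjugate if and only if there exist $\theta$ and $\kappa$ as in Theorem \ref{thm:main} with $\kappa[1_A]=[1_B]$ in $K_0^G(B)$.
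\end{cor}
\begin{proof}
Only sufficiency needs a proof. Take a positive element $h\in\Z$ with spectrum $[0,1]$. Let $\Z_1$ be the hereditary subalgebra of $M_2(\Z)$ generated by $1\oplus h$, and let $\tau_1$ be its tracial state. Then $A\otimes\Z_1\in\mathcal{S}$, its tracial states are the $\tau\otimes\tau_1$ with $\tau\in T_1(A)$, and $\alpha\otimes\id$ is outer. The same holds for $B$.

The set $T_1(A)$ is the set of $\|\cdot\|_2$-continuous tracial states on $\M_A$, so $\theta$ identifies it with $T_1(B)$. Hence $\theta\otimes\id$ extends to a tracial conjugacy $\M_{A\otimes\Z_1}\to\M_{B\otimes\Z_1}$, which is compatible with $\kappa\otimes1$. Put $r=1_A\otimes(1\oplus0)$ and $r'=1_B\otimes(1\oplus0)$. Proposition \ref{pro:key} gives a conjugacy $\Phi\colon A\otimes\Z_1\to B\otimes\Z_1$ with $[\Phi(r)]=[r']$ in $K_0^G(B\otimes\Z_1)$.

The crossed product is simple \cite{Ki}, so this group is $K_0(B^G\otimes\Z_1)$. The algebra $B^G\otimes\Z_1$ has stable rank one by \cite[Theorem 6.7]{Ro}. Hence $\Phi(r)$ and $r'$ are equivalent in it. Cutting down by these projections, we see that $\alpha\otimes\id_\Z$ is conjugate to $\beta\otimes\id_\Z$.
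\end{proof}

\begin{rem}
(i) The absorption hypothesis in Corollary \ref{cor:unital} holds whenever $A$ and $B$ are $\Z$-stable. It holds up to cocycle conjugacy by the preprints \cite{OA} and \cite{Ga2}, and for finite groups this implies conjugacy \cite{Sz1}. For strongly outer actions, the corollary is a conjugacy version of the finite group case of \cite[Theorem A]{Ga1}. \\
(ii) For actions that are $KK^G$-equivalent to zero, the condition on $\kappa$ is empty. Thus Theorem \ref{thm:main} contains the classification of $\W$-absorbing actions in \cite{Na4}.
\end{rem}

\section{Actions on $\W$}\label{sec:W}
We begin with the construction of models. It adapts inductive limits of the type used by Dadarlat \cite{Da}.

\begin{pro}\label{pro:range}
Every separable nuclear $G$-algebra $D$ is $KK^G$-equivalent to a monotracial algebra in $\mathcal{S}$ with a strongly outer action.
\end{pro}
\begin{proof}
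First, we replace $D$ by a residually finite-dimensional algebra. Write $\mathrm{Cone}(X)=C_0((0,1],X)$. Since $\mathrm{Cone}(D)$ is quasidiagonal \cite{Vo}, it embeds into some $\prod M_{k_n}/\bigoplus M_{k_n}$. Replacing $M_{k_n}$ by $C(G,M_{k_n})$, we make the embedding equivariant. Let $E_0$ be the preimage of $\mathrm{Cone}(D)$ in the product. Let $E$ be the preimage of the double suspension of $D$ under $\mathrm{Cone}(E_0)\to\mathrm{Cone}(\mathrm{Cone}(D))$. The kernel of this map is a cone. Hence $E$ is separable, nuclear, residually finite-dimensional and $KK^G$-equivalent to $D$.

Choose unitary representations $V_n=V_n'\otimes\ell^2(G)$ of finite dimensions $d_n\to\infty$ and unital equivariant homomorphisms $\pi_n\colon E^\dagger\to B(V_n')\otimes1$ whose kernels decrease and have zero intersection.

Let $\Z_0$ be the monotracial stably projectionless algebra in Robert's class with $K_0=\mathbb{Z}$, $K_1=0$ and zero pairing (see \cite[Example 5.6]{Na1}). It is $KK$-equivalent to $\mathbb{C}$. Robert's classification of homomorphisms \cite{Rob} gives embeddings $s\colon\W\to\Z_0$ and $t\colon\Z_0\to\W$. We may take them nondegenerate, since the hereditary subalgebras generated by their images are isomorphic to $\Z_0$ and $\W$ by the same classification. Let $G$ act trivially on $\W$ and $\Z_0$, and put
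$$
W_0=1\otimes s(\W),\qquad F=E\otimes\Z_0+W_0\subset E^\dagger\otimes\Z_0 .
$$
Then $F$ is nuclear and $KK^G$-equivalent to $D$, and $W_0$ contains an approximate unit of $F$. Let $\rho_n\colon F\to B(V_n)\otimes W_0$ be the restriction of $\pi_n\otimes(s\circ t)$. Put $L_1=\mathbb{C}$, $L_{n+1}=L_n\otimes B(\mathbb{C}\oplus V_n)$ and $A_n=L_n\otimes F$. Let $A$ be the inductive limit along the nondegenerate embeddings $\id_{L_n}\otimes(\id_F\oplus\rho_n)$.

Since $\W$ is $KK$-contractible, we have $[\rho_n]=0$. So the connecting maps are $KK^G$-equivalences. By the Milnor sequence for nuclear inductive systems \cite[Section 2]{MNe}, so is $F\to A$.

Let $0\neq x\in A_n$. For large $m$ we have $(\id\otimes\rho_m)(x)\neq0$. Hence the image of $x$ in $A_{m+1}$ has a non-zero diagonal block in the simple full subalgebra $L_m\otimes B(V_m)\otimes W_0$. It follows that $A$ is simple.

The copy of $\W$ in $A_1$ contains an approximate unit of $A$, so $A$ is non-unital and has no unbounded traces. Let $\tau_m$ be the tracial state on $A_m$ obtained from the unique one on $L_m\otimes B(V_m)\otimes W_0$ by composing with $\id\otimes\rho_m$. A limit point of $(\tau_m)$ is a tracial state on $A$. Every tracial state on $A_{m+1}$ restricts on $A_m$ to $(\tau'+d_m\tau_m)/(1+d_m)$ for some tracial state $\tau'$. Since $d_m\to\infty$, the algebra $A$ has exactly one tracial state.

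Let $r_m\in L_{m+1}\subset M(A)$ be the projection onto $V_m'\otimes\delta_1$ in the last tensor factor. It commutes with $A_m$, it is orthogonal to $g(r_m)$ for $g\neq1$, and its trace tends to $1/|G|$. Inner automorphisms of $\M_A$ act trivially on central sequences, so the action is strongly outer. Finally, replace $A$ by $A\otimes\Z$.
\end{proof}

\begin{thm}\label{thm:strong}
Let $G$ be a finite group. Two strongly outer actions of $G$ on $\W$ are conjugate if and only if they are cocycle conjugate, if and only if they are $KK^G$-equivalent. Moreover $KK^G$-equivalence gives bijections between the following sets: \\
(i) conjugacy classes of strongly outer actions of $G$ on $\W$; \\
(ii) $KK^G$-equivalence classes of separable nuclear $G$-algebras whose underlying C$^*$-algebra is $KK$-contractible; \\
(iii) cocycle conjugacy classes of outer actions of $G$ on $\mathcal{O}_2\otimes\mathbb{K}$.
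\end{thm}
\begin{proof}
Cocycle conjugate actions are $KK^G$-equivalent. Conversely, let $\kappa$ be a $KK^G$-equivalence. A tracial conjugacy exists by Jones' theorem. Since $N$ is trivial and $KK(\W,\M_\W)=0$, condition (ii) of Theorem \ref{thm:mono} holds. This proves the first assertion.

The map from (i) to (ii) is surjective by Proposition \ref{pro:range} and the characterization of $\W$. The map from (iii) to (ii) is injective by \cite{GS2}. It is surjective because every separable nuclear $G$-algebra is $KK^G$-equivalent to an outer action on a stable Kirchberg algebra \cite[Theorem 2.1]{Me}, and $\mathcal{O}_2\otimes\mathbb{K}$ is the only $KK$-contractible one.
\end{proof}

An action belongs to the \textit{equivariant bootstrap class} if it is $KK^G$-equivalent to an action on a type I C$^*$-algebra. Its crossed product then satisfies the UCT. For an action $\alpha$ of $\mathbb{Z}_p$ on $\W$, let $\mathrm{Ell}(\alpha)$ consist of $K_0$, $K_1$ and $T_1$ of $\W\rtimes_\alpha\mathbb{Z}_p$, together with the pairing and the maps induced by the dual action. Let $e_\alpha\in M(\W\rtimes_\alpha\mathbb{Z}_p)$ be the average of the canonical unitaries, and let $\hat e_\alpha$ be the function on $T_1(\W\rtimes_\alpha\mathbb{Z}_p)$ given by evaluation at $e_\alpha$.

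\begin{thm}\label{thm:Zp}
Let $p$ be a prime, and let $\alpha$ and $\beta$ be outer actions of $\mathbb{Z}_p$ on $\W$ in the equivariant bootstrap class. They are cocycle conjugate if and only if $\mathrm{Ell}(\alpha)\cong\mathrm{Ell}(\beta)$. They are conjugate if and only if some such isomorphism carries $\hat e_\alpha$ to $\hat e_\beta$.
\end{thm}
\begin{proof}
Necessity is clear. Put $G=\mathbb{Z}_p$, and let $G$ act on the plane $\mathbb{C}$ by a faithful character $\chi$. The $G$-algebra $C_0(\mathbb{C}\setminus\{0\})$ is an extension of suspensions of $C(G)$, and $\W\otimes C(G)$ is $KK^G$-contractible. Hence evaluation at $0$ is a $KK^G$-equivalence $\W\otimes C_0(\mathbb{C})\to\W$. By Bott periodicity, $1-\chi\in R(G)$ acts invertibly on $(\W,\alpha)$. Therefore
\begin{equation}\label{eq:chi}
1+\chi+\dots+\chi^{p-1}=0\quad\text{in }KK^G(\W,\W).
\end{equation}
Modulo this relation, $p$ is a unit multiple of $(1-\chi)^{p-1}$, so $p$ is invertible as well. The same holds for $\beta$.

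Under these conditions the universal coefficient theorem \cite[Theorem 1.1]{MNa} says that every graded $R(G)$-module map $K_*(\W\rtimes_\alpha G)\to K_*(\W\rtimes_\beta G)$ lifts to $KK^G$. The module structure is given by the dual action. Thus an isomorphism $\mathrm{Ell}(\alpha)\cong\mathrm{Ell}(\beta)$ lifts to a class $\kappa$. It is invertible, because its cone lies in the bootstrap class and has vanishing $K_*$ and $K_*^G$.

If $\alpha$ is strongly outer, then its crossed product has a unique tracial state. Otherwise the generator acts on $\M_\W$ as $\Ad(u)$ with $u^p=1$, and there are $p$ choices of $u$. Each choice gives a homomorphism $\W\rtimes_\alpha G\to\M_\W$ and hence a tracial state $\tau_u$. These are exactly the extremal tracial states (see \cite[Section 2.2]{Na1} and \cite[Section 1.3]{Na4}). The dual action permutes them by multiplying $u$ by roots of unity. The number $\hat e_\alpha(\tau_u)$ is the trace of the spectral projection of $u$ at $1$.

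Hence either both actions are strongly outer, and Theorem \ref{thm:strong} applies, or neither is. In the second case, fix $u$ for $\alpha$ and choose $u'$ for $\beta$ so that $\tau_{u'}$ corresponds to $\tau_u$. Then $\tau_{\zeta u'}$ corresponds to $\tau_{\zeta u}$ whenever $\zeta^p=1$. If $\hat e_\alpha$ corresponds to $\hat e_\beta$, then $u$ and $u'$ have the same spectral distribution. So some automorphism $\theta$ of $\M_\W$ maps $u$ to $u'$. It is a tracial conjugacy, and condition (iii) of Theorem \ref{thm:mono} holds with $d=1$. Thus $\alpha$ and $\beta$ are conjugate.

Finally, $\mathrm{Ell}(\alpha\otimes\Ad(\lambda))\cong\mathrm{Ell}(\alpha)$, and $\hat e_{\alpha\otimes\Ad(\lambda)}$ is the constant $1/p$. Since $\W\otimes M_p\cong\W$, the assertion on cocycle conjugacy follows from Corollary \ref{cor:cocycle}.
\end{proof}

For an outer action $\alpha$ of $\mathbb{Z}_2$, Nawata's invariant $\epsilon(\alpha)$ is $1$ if $\alpha$ is strongly outer, and $|\tau(u)|$ if the generator acts on $\M_\W$ as $\Ad(u)$.

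\begin{cor}\label{cor:Z2}
Let $\alpha$ and $\beta$ be outer actions of $\mathbb{Z}_2$ on $\W$ in the equivariant bootstrap class. They are cocycle conjugate if and only if their crossed products are isomorphic. They are conjugate if and only if, in addition, $\epsilon(\alpha)=\epsilon(\beta)$.
\end{cor}
\begin{proof}
By \eqref{eq:chi}, the dual action is $-1$ on $K$-theory. If there are two extremal tracial states, it exchanges them. Hence every isomorphism of the crossed products induces an isomorphism $\mathrm{Ell}(\alpha)\cong\mathrm{Ell}(\beta)$. The function $\hat e_\alpha$ equals $1/2$ in the strongly outer case, and otherwise takes the values $(1\pm\epsilon(\alpha))/2$ at the two extreme points. If $\epsilon(\alpha)=\epsilon(\beta)$, we can therefore match $\hat e_\alpha$ with $\hat e_\beta$, after composing with the dual action if necessary. Now apply Theorem \ref{thm:Zp}.
\end{proof}

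\begin{rem}
(i) The locally representable actions of \cite[Section 5]{Na1} are inductive limits of actions implemented by unitary representations on nuclear algebras satisfying the UCT. Hence they belong to the equivariant bootstrap class, and Corollary \ref{cor:Z2} contains \cite[Theorems 5.2 and 5.5]{Na1}. \\
(ii) Theorems \ref{thm:main} and \ref{thm:strong} need no bootstrap hypothesis. We do not know whether it can be omitted from Corollary \ref{cor:Z2}. By Proposition \ref{pro:range}, omitting it would imply that a separable nuclear $\mathbb{Z}_2$-algebra $D$ is $KK^{\mathbb{Z}_2}$-contractible whenever $D$ and $D\rtimes\mathbb{Z}_2$ are $KK$-contractible. This is a special case of a question raised in \cite{MNa}. \\
(iii) We have determined the range of the invariant only for strongly outer actions.
\end{rem}

\end{document}
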